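# The optimal convergence rate in periodic homogenization of convex fully nonlinear elliptic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the Dirichlet problem for $F(D^2u^\varepsilon,x/\varepsilon)=f$ converge uniformly to the homogenized solution at the optimal rate $O(\varepsilon)$ when $F$ is convex, uniformly elliptic and periodic. We assume no differentiability of $F$, no Cordes condition and no extra regularity of the homogenized solution. The constant does not depend on the modulus of continuity of $F$ in the fast variable. The same rate holds for Hamilton–Jacobi–Bellman equations with periodic drift and discount.

## 1. Introduction

Let $\mathcal S^n$ be the space of symmetric $n\times n$ matrices and let $\mathcal A=\{A\in\mathcal S^n:\lambda I\le A\le\Lambda I\}$. The Pucci operators are $\mathcal P^+(M)=\max_{A\in\mathcal A}A:M$ and $\mathcal P^-(M)=\min_{A\in\mathcal A}A:M$. We study

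$$F(D^2u^\varepsilon,x,x/\varepsilon)=0\ \text{ in }\Omega,\qquad u^\varepsilon=g\ \text{ on }\partial\Omega,\tag{1.1}$$

where $F:\mathcal S^n\times\mathbb R^n\times\mathbb R^n\to\mathbb R$ satisfies the following conditions.

* **(F1)** $F(M,x,y)$ is $\mathbb Z^n$-periodic in $y$, and $\mathcal P^-(M-N)\le F(M,x,y)-F(N,x,y)\le\mathcal P^+(M-N)$.
* **(F2)** $|F(0,x,y)|\le K$, $F$ is $K$-Lipschitz in $x$, and $(M,x)\mapsto F(M,x,y)+K|x|^2$ is convex.
* **(F3)** $|F(M,x,y)-F(M,x,y')|\le L(1+|M|)|y-y'|^{\gamma'}$ for some $L,\gamma'>0$.

The model case is $F(M,y)-f(x)$ with $F$ convex in $M$ and $f\in C^{1,1}$. Condition (F3) only serves to make solutions classical. Concave operators are covered by changing the sign of $u^\varepsilon$.

The effective operator $\bar F(P,x)$ is the unique constant for which the cell problem

$$F(P+D_y^2w,x,y)=\bar F(P,x)\tag{1.2}$$

has a periodic solution. Evans [E] proved that $u^\varepsilon$ converges uniformly to the solution of

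$$\bar F(D^2\bar u,x)=0\ \text{ in }\Omega,\qquad \bar u=g\ \text{ on }\partial\Omega.\tag{1.3}$$

### Previous results

For linear equations the rate $O(\varepsilon)$ is classical [BLP]. Guo, Tran and Yu [GTY] showed that it is optimal for generic smooth coefficients. For nonlinear equations the known results are as follows.

* Caffarelli and Souganidis [CS] proved an algebraic rate with a non-explicit exponent, without convexity.
* Camilli and Marchi [CM] and Marchi [M] treated convex equations in $\mathbb R^n$, also allowing the leading coefficients to depend on $x$. Their exponents are governed by the Hölder exponent of $D^2\bar u$. The linear rate is reached only in regular cases.
* Kim and Lee [KL1] obtained the rate $O(\varepsilon)$, and higher-order expansions, for sufficiently smooth concave operators. This excludes, in general, even the maximum of two linear operators.
* Sprekeler and Tran [ST] recently obtained rates for Bellman and Isaacs equations under a Cordes condition on the diffusion matrices.

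Optimal rates are known for two neighbouring problems: convex first-order Hamilton–Jacobi equations [TY], and Monge–Ampère equations with a sufficiently regular effective solution [JLTT].

The obstacle for (1.1) is that the two-scale expansion produces an error $\varepsilon|D^3\bar u|$. The Evans–Krylov theorem gives only $\bar u\in C^{2,\alpha}$, with $\alpha$ depending on $n$ and $\Lambda/\lambda$. To my knowledge, for general convex $F$ in arbitrary dimension, no rate with an exponent independent of $\Lambda/\lambda$ was known.

### New results

**Theorem 1.** *Assume (F1)–(F3). Let $\Omega$ be a bounded $C^{2,\gamma}$ domain, $0<\gamma<1$, and let $\|g\|_{C^{2,\gamma}(\bar\Omega)}\le K$. Then for every $\varepsilon>0$,*

$$\|u^\varepsilon-\bar u\|_{L^\infty(\Omega)}\le CK\varepsilon,\qquad C=C(n,\lambda,\Lambda,\gamma,\Omega).$$

The exponent is optimal by [GTY]. The constant does not depend on $L$ or $\gamma'$.

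For the second result, let

$$\mathcal H(M,p,z,x,y)=\sup_{i\in I}\{A_i(y):M+\beta_i(y)\cdot p-c_i(y)z-f_i(x,y)\}.$$

Assume that $A_i\in\mathcal A$, $|\beta_i|\le\Lambda$, $0\le c_i\le\Lambda$ and $\|f_i(\cdot,y)\|_{C^{1,1}(\mathbb R^n)}\le K$. Assume also that all coefficients are periodic and Hölder continuous in $y$, uniformly in $i$ and $x$. Define $\bar{\mathcal H}$ by the cell problem with $(p,z,x)$ frozen.

**Theorem 2.** *Let $\Omega$ and $g$ be as in Theorem 1. The solutions of*

$$\mathcal H(D^2u^\varepsilon,Du^\varepsilon,u^\varepsilon,x,x/\varepsilon)=0,\qquad \bar{\mathcal H}(D^2\bar u,D\bar u,\bar u,x)=0$$

*in $\Omega$ with boundary values $g$ satisfy $\|u^\varepsilon-\bar u\|_{L^\infty(\Omega)}\le CK\varepsilon$, with $C=C(n,\lambda,\Lambda,\gamma,\Omega)$.*

We do not treat nonconvex operators, or diffusion matrices that depend on the slow variable.

### Method

The starting point is an idea that S. Kim [K] introduced to prove uniform $W^{2,p}$ estimates. He measures an *effective Hessian* of $u^\varepsilon$, allowing errors of order $\varepsilon^2$. He then subtracts the corrector associated with a mesoscopic average of the Hessian. What remains satisfies Pucci inequalities and is controlled by the oscillation of the Hessian, with no regularity of $F$.

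We realize the effective Hessian as a matrix field and show that the homogenization defect is *quadratic* in its oscillation at scale $\sqrt\varepsilon$. The new ingredient is that convexity compensates for this defect. A mollified supersolution of a convex equation is again a supersolution, as in the error analysis of numerical schemes by Krylov [Kr] and Barles and Jakobsen [BJ]. If the kernel dominates its own derivatives, one may also subtract a Bernstein-type term. This makes the supersolution strict by the square of its third derivatives (Lemma 3). No theorem of [K] is used.

## 2. Preliminaries

Constants $c,C$ depend only on $n,\lambda,\Lambda,\gamma,\Omega$. We use the classical maximum principle and two standard results.

**Hölder estimate** ([GT, Corollaries 9.24 and 9.28]). Suppose $\mathcal P^-(D^2v)\le a$ and $\mathcal P^+(D^2v)\ge-a$ in $B_R$. Then, for some $\alpha_1\in(0,1)$,

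$$\operatorname{osc}_{B_t}v\le C(t/R)^{\alpha_1}\big(\|v\|_{L^\infty(B_R)}+aR^2\big),\qquad t\le R.\tag{2.1}$$

If the inequalities hold in $\Omega$ and $v=0$ on $\partial\Omega$, then (2.1) holds for the zero extension of $v$ on every ball of radius $R\le C$.

**Evans–Krylov–Safonov theory** ([CC, Theorems 6.6 and 8.1], [S]). Let $G(M,p,z,x)$ be uniformly elliptic, convex in $(M,p,z)$, Lipschitz in $(p,z)$ and nonincreasing in $z$. Suppose it is Hölder continuous in $x$ with seminorm $O(1+|M|+|p|+|z|)$. Then solutions of $G=0$ satisfy interior $C^{2,\alpha_0}$ estimates for some $\alpha_0>0$. The Dirichlet problem with $C^{2,\gamma}$ domain and data has a unique solution in $C^{2,\alpha_0}(\bar\Omega)$, with norm bounded in terms of the data and the structure constants.

### Correctors

Replacing $F(M,x,y)$ by $K^{-1}F(KM,x,y)$ and $g$ by $g/K$, we assume $K=1$. Write $Q=(P,x)$, and let $w(Q,\cdot)$ be the periodic solution of (1.2) with $w(Q,0)=0$; see [E]. Its $C^{2,\alpha_0}$ norm is at most $C_F(1+|Q|)$. The constant $C_F$ depends on (F3) and is used only to justify differentiation under integral signs.

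Let $\chi\in C^2$ be periodic. Evaluating (1.2) at the extrema of $w-\chi$ gives

$$\min_yF(P+D^2\chi,x,y)\le\bar F(P,x)\le\max_yF(P+D^2\chi,x,y).\tag{2.2}$$

Taking for $\chi$ zero, another corrector, or a convex combination of two correctors shows that $\bar F$ satisfies (F1) and (F2). Hence $\|\bar u\|_{C^{2,\alpha_0}(\bar\Omega)}\le C$, with $\alpha_0$ and $C$ independent of (F3). We extend $\bar u$ to a compactly supported function with $\|\bar u\|_{C^2(\mathbb R^n)}\le C$.

A periodic function satisfying the hypotheses of (2.1) in $\mathbb R^n$ has oscillation at most $Ca$, as one sees by taking $R$ large. Therefore

$$|w(Q,y)-w(Q',y)|\le C|Q-Q'|,\qquad |w(Q,y)|\le C\big(|P|+\sup|F(0,x,\cdot)|\big).\tag{2.3}$$

**We may assume that $F$ is smooth.** Its mollifications $F_k$ in all variables satisfy (F1)–(F3) with $K=1+o(1)$ and converge locally uniformly to $F$. By (2.2), $\bar F_k\to\bar F$ locally uniformly. Since $u^\varepsilon,\bar u\in C^2(\bar\Omega)$, the maximum principle shows that the corresponding solutions converge uniformly for fixed $\varepsilon$. From now on $F$ is smooth, and so is each $w(Q,\cdot)$.

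### A kernel and a barrier

On $\mathbb R^N$ let

$$\rho(z)=c_N(1+|z|^2)^{-N-3},\qquad \rho_r=r^{-N}\rho(\cdot/r),$$

normalized to be a probability density. It is even, has finite moments of every order below $N+6$, and satisfies

$$|D^j\rho_r|\le Cr^{-j}\rho_r\qquad(j\le4).\tag{2.4}$$

Given $\delta>0$, write $\langle z\rangle=1+|z|/\delta$. For $N=n$ and $r\le\delta$,

$$\rho_r\le(\delta/r)^n\rho_\delta,\qquad \rho_\delta(z)\le C\langle z-x\rangle^{2n+6}\rho_\delta(x),\qquad \rho_\delta*\rho_r\le C\rho_\delta.\tag{2.5}$$

The last inequality is trivial at points $|x|\le\delta$. At other points, split the convolution integral at $|z|=|x|/2$.

Set

$$d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega),\qquad b=\delta^2+(1+d/\delta)^{-3}.$$

Then $b\ge1$ outside $\Omega$ and $b(z)\le\langle z-x\rangle^3b(x)$. In particular, $cb\le\rho_r*b\le Cb$ for $r\le\delta$.

There is $\delta_0\in(0,1/(8n))$ such that for each $\delta\le\delta_0$ some $S\in C^2(\bar\Omega)$ satisfies

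$$0\le S\le C\delta^2,\qquad\mathcal P^+(D^2S)\le-b\quad\text{in }\Omega.\tag{2.6}$$

To see this, take $\tilde d\in C^2(\bar\Omega)$ positive in $\Omega$ and equal to $d$ near $\partial\Omega$. Put $S_0=\delta^2[1-(1+\tilde d/\delta)^{-1}]$. If $d_0$ and $\delta_0$ are small, then where $d\le d_0$,

$$\mathcal P^+(D^2S_0)\le(1+d/\delta)^{-3}\big(-2\lambda+C(\delta+d)\big)\le-\lambda(1+d/\delta)^{-3}.$$

Where $d\ge d_0$, both $|D^2S_0|$ and $(1+d/\delta)^{-3}$ are at most $C\delta^3$. So $S=\lambda^{-1}S_0+C\delta^2(R_0^2-|x|^2)$ works, where $\Omega\subset B_{R_0}$.

## 3. Two regularization lemmas and the upper bound

**Lemma 3.** *Let $H>0$ and $0<r\le\delta$. Suppose $V\in C^2(\mathbb R^n)$ satisfies $|D^2V|\le H$ and $\bar F(D^2V,x)\le h$ in $\mathbb R^n$, where $h\ge0$ is bounded and measurable. Put*

$$\Gamma=\rho_\delta*|D^3(\rho_r*V)|^2.$$

*Then there is a smooth $\varphi$ with*

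$$|\varphi-V|\le CH\delta^2,\quad|D^2\varphi|\le CH,\quad|D^3\varphi|^2\le C\Gamma,\quad|D^4\varphi|\le CH\delta^{-2},$$

*and*

$$\bar F(D^2\varphi,x)\le C\delta^2+C\rho_\delta*h-c\,r^2H^{-1}\Gamma.\tag{3.1}$$

*Proof.* For a small constant $\kappa>0$ define

$$V_1=\rho_r*V,\qquad V_2=V_1-\kappa r^2H^{-1}|D^2V_1|^2,\qquad\varphi=\rho_\delta*V_2.$$

Since $\bar F+|x|^2$ is convex, $\bar F$ is a supremum of functions

$$l(P,x)=A:P+\beta\cdot x+a-|x|^2.$$

By ellipticity, each such $A$ lies in $\mathcal A$. Fix one of these functions and let $G=h-l(D^2V,\cdot)$. Then $G\ge0$, and with $c_0=\int|z|^2\rho$,

$$l(D^2V_1,x)=c_0r^2+\rho_r*h-\rho_r*G.\tag{3.2}$$

Differentiate (3.2) twice. Because $h$ and $G$ are nonnegative, (2.4) gives

$$|A:D^2\partial_{ij}V_1|\le C+Cr^{-2}\rho_r*(h+G).$$

Consequently

$$A:D^2|D^2V_1|^2\ge2\lambda|D^3V_1|^2-CH\big(1+r^{-2}\rho_r*(h+G)\big).$$

Choose $\kappa$ with $C\kappa\le1$. The term $-\rho_r*G$ in (3.2) then absorbs the new term containing $G$, and

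$$l(D^2V_2,x)\le Cr^2+2\rho_r*h-2\lambda\kappa r^2H^{-1}|D^3V_1|^2.$$

Neither $\kappa$ nor $C$ depends on $l$. Convolving with $\rho_\delta$, using (2.5), and taking the supremum over $l$ proves (3.1).

For the third derivatives, place two derivatives on the kernel in the quadratic term:

$$|D^3\varphi|\le\rho_\delta*|D^3V_1|+Cr^2H^{-1}|D^2\rho_\delta|*\big(|D^2V_1||D^3V_1|\big)\le C\rho_\delta*|D^3V_1|.$$

Jensen's inequality gives $|D^3\varphi|^2\le C\Gamma$. The remaining bounds follow from (2.4), the evenness of $\rho$, and the bounds $|D^2V_1|\le H$ and $|V_2-V_1|\le\kappa Hr^2$. ∎

The same device, applied in the parameter $Q$, yields a quantitative form of Evans's perturbed test function.

**Lemma 4.** *For $\varphi\in C^4(\bar\Omega)$ and $\sigma>0$ there is $\varphi^\varepsilon\in C^2(\bar\Omega)$ such that $|\varphi^\varepsilon-\varphi|\le C\varepsilon^2(1+\sigma+|D^2\varphi|)$ and*

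$$F(D^2\varphi^\varepsilon,x,x/\varepsilon)\le\bar F(D^2\varphi,x)+C\,\mathcal R_\sigma[\varphi],$$

*where*

$$\mathcal R_\sigma[\varphi]=\sigma+\frac{\varepsilon^2}{\sigma}\big(1+|D^3\varphi|^2\big)+\varepsilon^2|D^4\varphi|.$$

*Proof.* All convolutions in this proof are in $Q\in\mathcal S^n\times\mathbb R^n$. Put

$$w_1=\rho_\sigma*w,\qquad w_2=w_1-\kappa\sigma|D_Qw_1|^2,\qquad W=\rho_\sigma*w_2.$$

By (2.3) and (2.4), $|D_Qw_1|+\sigma|D_Q^2w_1|\le C$. Hence

$$|W-w|\le C\sigma,\qquad|D_QW|+\sigma|D_Q^2W|\le C.\tag{3.3}$$

Fix $Q_0=(P_0,x_0)$ and $y_0$. Let $M\mapsto A:M+a$, with $A\in\mathcal A$, be an affine minorant of $F(\cdot,x_0,y_0)$. Since $F$ and $\bar F$ are Lipschitz in their first two arguments, (1.2) gives

$$G(Q):=\bar F(Q_0)+C|Q-Q_0|-A:\big(P_0+D_y^2w(Q,y_0)\big)-a\ge0.$$

Write $G_0=\rho_\sigma*G(Q_0)$. Convolve the definition of $G$ with $\rho_\sigma$ and with $D\rho_\sigma$. At $(Q_0,y_0)$ we obtain

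$$A:(P_0+D_y^2w_1)+a\le\bar F(Q_0)+C\sigma-G_0,\qquad|A:D_y^2D_Qw_1|\le C+C\sigma^{-1}G_0.$$

The second bound implies

$$A:D_y^2|D_Qw_1|^2\ge2\lambda|D_yD_Qw_1|^2-C-C\sigma^{-1}G_0.$$

For small $\kappa$ the terms containing $G_0$ are absorbed as in Lemma 3. Taking the supremum over affine minorants, we get for all $(Q,y)$

$$F(P+D_y^2w_2,x,y)\le\bar F(Q)+C\sigma-c\sigma|D_yD_Qw_1|^2.$$

Moreover,

$$|D_yD_QW|\le\rho_\sigma*|D_yD_Qw_1|+C\sigma|D\rho_\sigma|*|D_yD_Qw_1|\le C\rho_\sigma*|D_yD_Qw_1|.$$

Convolve the inequality for $w_2$ with $\rho_\sigma$. The Lipschitz bounds, convexity in $M$ and Jensen's inequality give

$$F(P+D_y^2W,x,y)\le\bar F(Q)+C\sigma-c\sigma|D_yD_QW|^2.\tag{3.4}$$

Now set $Q(x)=(D^2\varphi(x),x)$ and $\varphi^\varepsilon=\varphi+\varepsilon^2W(Q(x),x/\varepsilon)$. By (3.3),

$$|D^2\varphi^\varepsilon-D^2\varphi-D_y^2W|\le C\big(\varepsilon|D_yD_QW||DQ|+\varepsilon^2\sigma^{-1}|DQ|^2+\varepsilon^2|D^4\varphi|\big).$$

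Apply Young's inequality to the first term on the right and use (3.4). The bound on $\varphi^\varepsilon-\varphi$ follows from (2.3) and (3.3). ∎

**Linear operators.** The proof used only ellipticity, convexity in $M$, the Lipschitz bound in $x$, and (2.3). It therefore applies to

$$\ell(M,x,y)=A(y):M+\beta(y)\cdot(x-x_0),$$

where $x_0\in\Omega$ and $A,\beta$ are smooth and periodic with $A(y)\in\mathcal A$ and $|\beta|\le1$. By linearity and (2.2), the effective operator is $\bar\ell(P,x)=\bar A:P+\bar\beta\cdot(x-x_0)$, with $\bar A\in\mathcal A$ and $|\bar\beta|\le1$.

Apply the lemma with $-\beta$ and $-v$ in place of $\beta$ and $\varphi$, and change signs. For each $v\in C^4(\bar\Omega)$ this gives $v^\varepsilon$ with

$$\ell(D^2v^\varepsilon,x,x/\varepsilon)\ge\bar\ell(D^2v,x)-C\mathcal R_\sigma[v],\qquad|v^\varepsilon-v|\le C\varepsilon^2(1+\sigma+|D^2v|).\tag{3.5}$$

The constants do not depend on the smoothness of $A$ and $\beta$. This is essential in Section 5.

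**Proposition 5.** *If $\varepsilon\le\delta_0^2$, then $u^\varepsilon\le\bar u+C\varepsilon$ in $\Omega$.*

*Proof.* Apply Lemma 3 with $V=\bar u$, $H=C$, $r=\delta=\sqrt\varepsilon$ and $h=Cb$. Then apply Lemma 4 with $\sigma=\Theta\varepsilon$, where $\Theta\ge1$. This gives

$$F(D^2\varphi^\varepsilon,x,x/\varepsilon)\le C\Theta b-c\varepsilon\Gamma+C\Theta^{-1}\varepsilon\Gamma.$$

Fix $\Theta$ so large that the last two terms have nonpositive sum. Then $|\varphi^\varepsilon-\bar u|\le C\varepsilon$. By (2.6), $\varphi^\varepsilon+CS+C\varepsilon$ is a supersolution of (1.1), and the maximum principle concludes the proof. ∎

## 4. The effective Hessian

For the lower bound we apply Lemma 3 to a regularization of $u^\varepsilon$. This requires estimates on its effective Hessian.

Fix an even smooth probability density $\eta$, supported in $B_n$, with $\sum_{k\in\mathbb Z^n}\eta(\cdot+k)=1$. A mollified indicator function of the centred unit cube will do. Put $\eta_t=t^{-n}\eta(\cdot/t)$. Convolution with $\eta_\varepsilon$ maps every $\varepsilon\mathbb Z^n$-periodic function to a constant.

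The next lemma is a variant of the uniform estimates of [AL] and [KL2]. We prove it by their compactness method.

**Lemma 6.** *There is $\alpha=\alpha(n,\lambda,\Lambda)\in(0,1)$ with the following property. Let $u\in C^2$ solve $F(D^2u,x,x/\varepsilon)=0$ in a ball $B_R$ with any centre, where $R\ge8n\varepsilon$. Let $q$ be a polynomial of degree at most two, and put*

$$u_\flat=\eta_\varepsilon*u,\qquad a=R^{-2}\|u-q\|_{L^\infty(B_R)}+(\varepsilon/R)^2(1+|D^2q|)+R.$$

*Then in the concentric ball $B_{R/4}$,*

$$\sum_{j=0}^2R^{j-2}|D^j(u_\flat-q)|+R^\alpha[D^2u_\flat]_{C^\alpha}+\varepsilon|D^3u_\flat|\le Ca,\tag{4.1}$$

$$|u-u_\flat|\le C\varepsilon^2(1+|D^2q|+a).\tag{4.2}$$

*Proof.* Fix $x_0\in B_{R/2}$. For polynomials $p$ of degree at most two and $t\le R/2$, put

$$p^\sharp=p+\varepsilon^2w(D^2p,x_0,\cdot/\varepsilon),\qquad\mathcal E(t)=\inf_p\,t^{-2}\|u-p^\sharp\|_{L^\infty(B_t(x_0))}.$$

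By (1.2) and (F2),

$$|F(D^2p^\sharp,x,x/\varepsilon)-\bar F(D^2p,x_0)|\le t\quad\text{in }B_t(x_0).\tag{4.3}$$

*Step 1.* We claim that there are $\mu\in(0,\frac14)$ and $k\ge1$, depending only on $n,\lambda,\Lambda$, such that

$$\mathcal E(\mu t)\le\tfrac12\big(\mathcal E(t)+kt\big)\qquad\text{whenever }t\ge k\varepsilon.\tag{4.4}$$

The number $\mu$ is specified below. Suppose (4.4) fails for each $k\in\mathbb N$, for some $F,u,x_0,\varepsilon,t$ depending on $k$. Put $a_k=\mathcal E(t)+kt$, and choose $p_k$ with $|u-p_k^\sharp|\le a_kt^2$ in $B_t(x_0)$. For a polynomial $\pi$ of degree at most two, define

$$p_{k,\pi}=p_k+a_kt^2\pi\Big(\frac{\cdot-x_0}{t}\Big),\qquad v_{k,\pi}(z)=\frac{(u-p_{k,\pi}^\sharp)(x_0+tz)}{a_kt^2}.$$

Let $v_k=v_{k,0}$ and $G_k(N)=a_k^{-1}\bar F(D^2p_k+a_kN,x_0)$. Then $|v_k|\le1$ in $B_1$, and (2.3) gives

$$|v_{k,\pi}-(v_k-\pi)|\le C|D^2\pi|k^{-2}.\tag{4.5}$$

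By (4.3), if $v_{k,\pi}$ has an interior local maximum, then $G_k(D^2\pi)\ge-1/k$. If it has an interior local minimum, then $G_k(D^2\pi)\le1/k$. Taking $\pi=\pm3|z|^2$ shows that $|G_k(0)|\le C$ for large $k$. Using (4.3) again, we find $\mathcal P^-(D^2v_k)\le C$ and $\mathcal P^+(D^2v_k)\ge-C$.

By (2.1), along a subsequence $v_k\to v$ and $G_k\to G$ locally uniformly. The operator $G$ is convex and uniformly elliptic, with $|G(0)|\le C$. The statements about local extrema, together with (4.5), show that $G(D^2v)=0$ in the viscosity sense.

The Evans–Krylov theorem now gives $\pi$ with $|v-\pi|\le C\mu^{2+\alpha_0}$ in $B_\mu$, where $C$ and $\alpha_0$ depend only on $n,\lambda,\Lambda$. We fix $\mu$ so that $C\mu^{\alpha_0}\le\frac14$. Then (4.5) yields $\mathcal E(\mu t)\le(\frac14+o(1))a_k$, a contradiction.

*Step 2.* Define $\alpha$ by $\mu^\alpha=\frac12$. By (2.3), $\mathcal E(R/2)\le Ca$. Iterate (4.4), and use $\mathcal E(t)\le(t'/t)^2\mathcal E(t')$ for $t\le t'$ to cover the remaining radii. We obtain polynomials $p_t$ with

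$$|u-p_t^\sharp|\le Ca\,t^2(t/R)^\alpha\quad\text{in }B_t(x_0),\qquad\varepsilon\le t\le R/2.\tag{4.6}$$

The function $\eta_\varepsilon*p_t^\sharp$ equals $p_t$ plus a constant. Taking $t=n\varepsilon$ therefore gives

$$|D^2u_\flat(x_0)-D^2p_{n\varepsilon}|+\varepsilon|D^3u_\flat(x_0)|\le Ca(\varepsilon/R)^\alpha.\tag{4.7}$$

Let $x_0\in B_{R/4}$ and $0<t\le R/4$. On $B_t(x_0)$, the function $u_\flat$ is within $Ca\,t^2(t/R)^\alpha$ of a quadratic polynomial. For $t\ge\varepsilon$ this follows by convolving (4.6) at radius $t+n\varepsilon$. For $t\le\varepsilon$ it follows from (4.7) and Taylor's formula.

Campanato's characterization of $C^{2,\alpha}$ gives the Hölder bound in (4.1). The lower derivatives are bounded by interpolation with $|u_\flat-q|\le CaR^2$.

Finally, (4.1) and (4.7) give $|D^2p_{n\varepsilon}|\le|D^2q|+Ca$. Since $|p^\sharp-\eta_\varepsilon*p^\sharp|\le C\varepsilon^2(1+|D^2p|)$, estimate (4.2) follows from (4.6) with $t=n\varepsilon$. ∎

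## 5. The lower bound

Let $e=u^\varepsilon-\bar u$ in $\Omega$ and $e=0$ outside $\Omega$. The next proposition has an a priori hypothesis on $e$, which is removed in Section 6.

**Proposition 7.** *Let $H\ge1$ and $\varepsilon\le\delta^2\le\delta_0^2$. Suppose that*

$$|e(x)-e(x')|\le H\delta^2\quad\text{whenever }|x-x'|\le\delta.\tag{5.1}$$

*Then $\bar u\le u^\varepsilon+CH\delta^2$ in $\Omega$, with $C$ independent of $H$, $\delta$ and $\varepsilon$.*

*Proof.* Let $u=\bar u+e$. This is a compactly supported continuous extension of $u^\varepsilon$.

**Step 1: the effective Hessian and its oscillation.** Take a smooth $\zeta:\mathbb R^n\to[0,1]$ with $\zeta=0$ where $d\le2\delta$, $\zeta=1$ where $d\ge3\delta$, and $|D^j\zeta|\le C\delta^{-j}$ for $j\le3$. Define

$$U=\zeta\,(\eta_\varepsilon*u)+(1-\zeta)\,(\eta_\delta*u)\in C_c^\infty(\mathbb R^n),\qquad P=D^2U.$$

By (5.1), for every $x$ there is an affine function $l_x$ with $|u-l_x|\le CH\delta^2$ in $B_{(n+1)\delta}(x)$. Thus $|D^j(\eta_\delta*u-l_x)|\le CH\delta^{2-j}$ in $B_\delta(x)$ for $j\le3$. If $d(x)>\delta$, Lemma 6 applies in $B_\delta(x)$ with $q=l_x$ and $a\le CH$. The product rule and $\varepsilon\le\delta^2$ give, for every $x\in\mathbb R^n$,

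$$|U-u|\le CH\delta^2b,\qquad|P|+\delta^\alpha[P]_{C^\alpha(B_{\delta/4}(x))}+\varepsilon|DP|\le CH.\tag{5.2}$$

Moreover, $|U-u|\le CH\varepsilon^2$ where $d\ge3\delta$.

Put $m=n+4$ and

$$\omega(x)=H\sqrt{b(x)}+\sup_z\frac{|P(z)-P(x)|}{\langle z-x\rangle^m}.$$

Then $H\delta\le\omega\le CH$, and the triangle inequality gives

$$\omega(z)\le2\langle z-x\rangle^m\omega(x).\tag{5.3}$$

We claim that for all $x$ and $z$,

$$|P(z)-P(x)|\le C\Big(\frac{|z-x|}\delta\Big)^\alpha\langle z-x\rangle^m\omega(x),\qquad\varepsilon|DP(x)|\le C\omega(x).\tag{5.4}$$

For $|z-x|\ge\delta/4$ the first bound follows from the definition of $\omega$, so only local estimates are needed. If $d(x)<4\delta$, then $\omega(x)\ge cH$ and (5.2) suffices. If $d(x)\ge4\delta$, let $q$ be the second-order Taylor polynomial of $U$ at $x$. In $B_\delta(x)$ we have

$$|u-q|\le CH\varepsilon^2+C\delta^2\omega(x)\le C\delta^2\omega(x).$$

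So Lemma 6 applies with $a\le C\omega(x)$, which proves (5.4).

**Step 2: the gain in Lemma 3 controls $\omega$.** For $\theta\in(0,1)$ put

$$r=\theta\delta,\qquad V=\rho_r*U,\qquad\Gamma=\rho_\delta*|D^3(\rho_r*V)|^2,\qquad\hat P=\rho_r*\rho_r*\rho_r*P.$$

The kernel $\rho$ has a finite moment of order $m+\alpha$, so (5.4) gives $|\hat P-P|\le C\theta^\alpha\omega$.

Next, $D\hat P=\rho_r*D^3(\rho_r*V)$. By Jensen's inequality and (2.5),

$$|D\hat P(z)|^2\le\theta^{-n}\Gamma(z)\le C\theta^{-n}\langle z-x\rangle^{2n+6}\Gamma(x).$$

Integrating along the segment from $x$ to $z$ gives

$$|\hat P(z)-\hat P(x)|\le C\theta^{-n/2}\delta\,\langle z-x\rangle^m\,\Gamma(x)^{1/2}.$$

Together with (5.3), these bounds imply

$$\omega\le H\sqrt b+C\theta^{-n/2}\delta\,\Gamma^{1/2}+C\theta^\alpha\omega.$$

Fix $\theta$ with $C\theta^\alpha\le\frac12$. From now on $r$ is comparable to $\delta$, and $\omega^2\le C(H^2b+\delta^2\Gamma)$. By (2.5), $\rho_\delta*\Gamma\le C\Gamma$. Hence

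$$\rho_\delta*\omega^2\le C(H^2b+\delta^2\Gamma).\tag{5.5}$$

**Step 3: $V$ is an approximate effective supersolution.** For $\Theta\ge1$ put

$$h=\Theta Hb+\frac{\omega^2}{\Theta H}.$$

We will prove that

$$\bar F(D^2V,x)\le C\rho_r*h\quad\text{in }\mathbb R^n,\tag{5.6}$$

with $C$ independent of $\Theta$. Outside $\Omega$ this is immediate, since the left side is at most $CH$ and $\rho_r*h\ge cH$.

Fix $x_0\in\Omega$. We freeze the corrector at the mesoscopic average of the effective Hessian. Set

$$P_0=D^2V(x_0)=\rho_r*P(x_0),\qquad Q_0=(P_0,x_0),\qquad w_0=w(Q_0,\cdot),$$

and

$$q_0(x)=\tfrac12\,x\cdot P_0x,\qquad\tilde u=u-q_0-\varepsilon^2w_0(\cdot/\varepsilon).$$

Let $A(y)$ and $\beta(y)$ be the derivatives $D_MF$ and $D_xF$ at $(P_0+D^2w_0(y),x_0,y)$. Let $\ell,\bar\ell,\bar A,\bar\beta$ be the corresponding objects in (3.5). The convexity in (F2), together with (1.1) and (1.2), gives

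$$\ell(D^2\tilde u,x,x/\varepsilon)\le-\bar F(Q_0)+|x-x_0|^2\quad\text{in }\Omega.\tag{5.7}$$

We test this inequality with a resolvent of $\bar A:D^2$. Put $\Pi(z)=(1+|z|^2/\delta^2)^m$. Choose $s=cr$, with $c\le1$ so small that

$$s^2|A':D^2\rho_r|\le\tfrac12\rho_r,\qquad s^2|A':D^2\Pi|\le\tfrac12\Pi\qquad\text{for all }A'\in\mathcal A.\tag{5.8}$$

Let $\Phi=\int_0^\infty e^{-t}\mathcal G_t\,dt$, where $\mathcal G_t$ is the centred Gaussian density with covariance $2ts^2\bar A$. Then $\Phi$ is the fundamental solution of $1-s^2\bar A:D^2$. It is a probability density, and

$$\int D\Phi=0,\qquad\int|D\Phi(z)|\langle z\rangle^m\,dz\le C/\delta.\tag{5.9}$$

Define

$$Y=\Phi*(U-q_0),\qquad p_0(x)=\bar F(Q_0)+\bar\beta\cdot(x-x_0)-|x-x_0|^2,$$

$$J=\bar A:D^2Y+p_0,\qquad v=Y+s^2p_0=U-q_0+s^2J.$$

Since $D^2Y=\Phi*(P-P_0)$, we have $|D^2v|\le CH$ and $J\le CH$ in $\mathbb R^n$. We claim the sharper bound

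$$J\le Ch\quad\text{in }\mathbb R^n.\tag{5.10}$$

It already holds outside $\Omega$, including on $\partial\Omega$, because $h\ge H$ there.

To prove it in $\Omega$, note that $D^3v=D\Phi*P$ and $D^4v=D\Phi*DP$. By (5.9), the definition of $\omega$, (5.3) and (5.4),

$$|D^3v|\le C\omega/\delta,\qquad|D^4v|\le C\omega/(\delta\varepsilon).$$

Take $\sigma=\Theta H\delta^2$. Since $\varepsilon\le\delta^2\le b$,

$$\mathcal R_\sigma[v]\le C\Big(\Theta H\delta^2+\frac{\omega^2}{\Theta H}+\delta\omega\Big)\le Ch.$$

A direct computation gives

$$\bar\ell(D^2v,x)=J-\bar F(Q_0)+|x-x_0|^2-2s^2\operatorname{tr}\bar A.$$

Let $v^\varepsilon$ be given by (3.5) and put $\psi=v^\varepsilon-\tilde u$. Subtracting (5.7) from the first inequality in (3.5) yields

$$A(x/\varepsilon):D^2\psi\ge J-Ch\quad\text{in }\Omega.$$

Also,

$$\psi-s^2J=(v^\varepsilon-v)+(U-u)+\varepsilon^2w_0(\cdot/\varepsilon).$$

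By (3.5), (5.2) and (2.3), it follows that $|\psi-s^2J|\le C\delta^2h$ on $\bar\Omega$. Therefore

$$\psi-s^2A(x/\varepsilon):D^2\psi\le C\delta^2h\ \text{ in }\Omega,\qquad\psi\le C\delta^2h\ \text{ on }\partial\Omega.$$

Fix $x_1\in\Omega$. By (5.3) and the corresponding bound for $b$, we have $h\le Ch(x_1)\Pi(\cdot-x_1)$. By (5.8) and the maximum principle,

$$\psi\le C\delta^2h(x_1)\Pi(\cdot-x_1)\quad\text{in }\Omega.$$

Evaluating at $x_1$ gives $s^2J(x_1)\le C\delta^2h(x_1)$. This proves (5.10).

The kernel $\Phi$ depends on $x_0$ through $\bar A$. To remove this dependence, put

$$\tilde\rho=\rho_r-s^2\bar A:D^2\rho_r.$$

By (5.8), $\tilde\rho$ is an even probability density with $\tilde\rho\le2\rho_r$. It satisfies $\tilde\rho*\Phi=\rho_r$, so

$$\tilde\rho*D^2Y(x_0)=\rho_r*P(x_0)-P_0=0.$$

Convolving (5.10) with $\tilde\rho$ now gives

$$\bar F(Q_0)-C\delta^2\le\tilde\rho*J(x_0)\le C\rho_r*h(x_0).$$

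Since $h\ge\delta^2$, this proves (5.6).

**Step 4: conclusion.** Apply Lemma 3 to $V$, with the Hessian bound $CH$ and the right-hand side in (5.6). By (2.5) and (5.5), the resulting $\varphi$ satisfies

$$\begin{aligned}\bar F(D^2\varphi,x)&\le C\delta^2+C\rho_\delta*h-c\,\delta^2H^{-1}\Gamma\\&\le C\Theta Hb+\big(C\Theta^{-1}-c\big)\delta^2H^{-1}\Gamma.\end{aligned}$$

Fix $\Theta$ so large that the last term is nonpositive. Then $\bar F(D^2\varphi,x)\le CHb$. Also,

$$|\varphi-u|\le|\varphi-V|+|V-U|+|U-u|\le CH\delta^2.$$

By (2.6), $\varphi+CHS+CH\delta^2$ is a supersolution of (1.3). Hence $\bar u\le u^\varepsilon+CH\delta^2$. ∎

## 6. Proof of Theorem 1

Let $E=\|e\|_{L^\infty}$, which we may assume is positive. Since $|F(D^2\bar u,x,y)|\le C$, we have $\mathcal P^-(D^2e)\le C$ and $\mathcal P^+(D^2e)\ge-C$ in $\Omega$. Also $e=0$ on $\partial\Omega$, so $E\le C$.

For a small constant $\nu\in(0,1)$ put $\delta=\nu\sqrt E$. Then $\delta\le\delta_0$. Estimate (2.1) with $R=\sqrt E$ gives

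$$|e(x)-e(x')|\le C_1\nu^{\alpha_1}E\quad\text{whenever }|x-x'|\le\delta,$$

with $C_1\ge1$. Thus (5.1) holds with $H=C_1\nu^{\alpha_1-2}$.

Suppose that $\varepsilon\le\delta^2$. Propositions 5 and 7 then give

$$E\le C\varepsilon+CH\delta^2\le C(\nu^2+\nu^{\alpha_1})E,$$

with $C$ independent of $\nu$. This is impossible once $\nu$ is fixed small enough. Hence $\varepsilon>\delta^2=\nu^2E$, that is, $E<\nu^{-2}\varepsilon$. ∎

## 7. Proof of Theorem 2

We remove the lower-order terms by adding two variables, a device in the spirit of Agmon's.

By (2.2), $\bar{\mathcal H}$ is uniformly elliptic, convex in $(P,p,z)$, Lipschitz in $(p,z,x)$ and nonincreasing in $z$. Hence $\|\bar u\|_{C^{2,\alpha_0}(\bar\Omega)}\le CK$ for some $\alpha_0\le\gamma$ that does not depend on the regularity in $y$.

For $t$ in the unit disc $B_1\subset\mathbb R^2$, let $k(t)=e^{t_1}\cos t_2$. Then $k\ge c$, $\Delta k=0$ and $\partial_{t_1}k=k$. Extend $k$ smoothly to $\mathbb R^2$ with compact support. Define $\mathbf A_i(y)\in\mathcal S^{n+2}$ by

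$$\mathbf A_i:D^2_{x,t}=A_i:D_x^2+\beta_i\cdot D_x\partial_{t_1}+N\Delta_t-c_i\,\partial_{t_1}^2.$$

For $N=N(\lambda,\Lambda)$ large, these matrices are uniformly elliptic, with constants $\lambda',\Lambda'$. For a function $u=u(x)$ and $t\in B_1$,

$$\mathbf A_i:D^2(ku)=k\,\big(A_i:D^2u+\beta_i\cdot Du-c_iu\big).$$

The operator

$$\mathbf F(\mathbf M,(x,t),y)=\sup_i\{\mathbf A_i(y):\mathbf M-k(t)f_i(x,y)\}$$

satisfies (F1)–(F3) in dimension $n+2$, with $CK$ in place of $K$. It does not depend on the two new fast variables. In $\Omega\times B_1$, the function $ku^\varepsilon$ solves its oscillating equation. The function $k\bar u$ solves its effective equation, the corrector being $k(t)$ times the corrector for $\mathcal H$.

Choose a $C^{2,\gamma}$ domain $\mathcal D$ with $\Omega\times B_{1/2}\subset\mathcal D\subset\Omega\times B_1$. For example, take $\mathcal D=\{\vartheta(x)>\chi(|t|)\}$. Here $\vartheta<1$ is a $C^{2,\gamma}$ defining function of $\Omega$, positive inside. The function $\chi$ is smooth, vanishes on $[0,\frac12]$, has $\chi'>0$ on $(\frac12,\infty)$, and satisfies $\chi(1)=1$.

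Let $Z$ solve the oscillating equation for $\mathbf F$ in $\mathcal D$ with boundary values $k\bar u$. Theorem 1 gives

$$|Z-k\bar u|\le CK\varepsilon\quad\text{in }\mathcal D.\tag{7.1}$$

Put $E=\|u^\varepsilon-\bar u\|_{L^\infty(\Omega)}$ and $\xi=u^\varepsilon-Z/k$. On $\partial\mathcal D$ we have $|\xi|\le E$, and $\xi=0$ on the part where $|t|\le\frac12$.

Since $k\xi$ is a difference of two solutions, at each point $\mathbf A:D^2(k\xi)=0$ for some $\mathbf A$ in the closed convex hull of the $\mathbf A_i(x/\varepsilon)$. Equivalently,

$$\mathcal M\xi:=\mathbf A:D^2\xi+2\mathbf A\,D\log k\cdot D\xi-\hat c\,\xi=0,\qquad0\le\hat c\le\Lambda.$$

Let $\tau=\frac14-|t|^2$ and $\Psi=a\,e^{\mu x_1}\tau_+^j$, with $a>0$ chosen so that $\sup_{\mathcal D}\Psi=1$. Where $\tau>0$,

$$\frac{\mathcal M\Psi}{\Psi}\ge\lambda'\mu^2-C(\mu+1)+4(\lambda'j^2-\Lambda'j)\frac{|t|^2}{\tau^2}-\frac{Cj}{\tau}.$$

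Fix $j\ge3$ with $\lambda'j>\Lambda'$. The sum of the last two terms is then bounded below, so $\mathcal M\Psi\ge0$ for a large fixed $\mu$.

Thus $E(1-\Psi)$ is a supersolution of $\mathcal M$ that dominates $|\xi|$ on $\partial\mathcal D$. The maximum principle gives $|\xi(x,0)|\le(1-c)E$ for $x\in\Omega$. Since $k(0)=1$, combining this with (7.1) gives $E\le(1-c)E+CK\varepsilon$. Hence $E\le CK\varepsilon$. ∎
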